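\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{{\mathbb{A}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\Gm}{{\mathbb{G}_m}}
\newcommand{\Oo}{{\mathcal{O}}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\Om}{{\Omega}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\Tam}{Tam}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
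\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\begin{document}

\title{Arithmetic vortices and Manin's conjecture \\
       for quotients of linear actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Manin and Peyre, with a thin exceptional
set, for every projective variety over a number field that is the
quotient of an open subset of a representation by a free action of a
connected reductive group. The proof carries the symplectic vortex
method from Riemann surfaces to number fields. The theorem covers the
projective moduli spaces of stable quiver representations. It also
covers all del Pezzo surfaces of degree five, where only the lines
have to be removed.
\end{abstract}

\tableofcontents


\section{Introduction}

Let $X$ be a smooth projective variety over a number field $F$ with
ad\`ele ring $\A$, and let $\Ht$ be the height attached to an adelic
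metric on $-K_X$. The {\bf Manin--Peyre formula} reads
\begin{equation}\label{eq:manin}
   \#\{x\in X(F)\setminus Z\,|\,\Ht(x)\le B\}
   \sim \alpha(X)\,b(X)\,\tau\bigl(X(\A)^{\Br}\bigr)\,B(\log B)^{\rho-1}.
\end{equation}
Here $\rho$ is the rank of $\Pic X$, $b(X)$ is the order of
$\Br X/\Br F$, $X(\A)^{\Br}$ is the Brauer--Manin set, $\tau$ is the
Tamagawa measure, and $\alpha(X)$ is a volume attached to the effective
cone (see Section~\ref{sec:heights}). The set $Z$ is {\bf thin}: it
lies in a finite union of sets $f(Y(F))$, where $Y$ is an integral
variety and $f:Y\to X$ is either not dominant or generically finite of
degree at least two. The conjecture of Manin and
Peyre~\cite{FMT,PE1,PE2} predicts~(\ref{eq:manin}), for a suitable $Z$,
whenever $X$ is Fano and $X(F)$ is not thin. We follow the formulation
in~\cite{DLTT,LST}. Most known cases rest on a large group of
automorphisms, on the circle method, or on the equations of one
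universal torsor at a time.

Our varieties are described by two hypotheses.
\begin{description}
\item[(H1)]
There are a connected reductive group $G$ over $F$, a representation
$V$ of $G$ over $F$, an invariant open set $V^\circ\subset V$, and a
$G$-torsor $\pi:V^\circ\to X$.
\item[(H2)]
The variety $X$ is projective of positive dimension.
\end{description}
The group need not be split and $X$ need not be Fano. We shall see that
$-K_X$ is always big. Over $\C$ the basic examples are the symplectic
quotients of a linear action with proper moment map, taken at a level
on which the action is free.

Such quotients are studied by Cieliebak, Gaio, Mundet i Riera and
Salamon in~\cite{CGMS}. Their idea is to replace a holomorphic map from
a Riemann surface to $X$ by a vortex. This is a $G$-bundle together
with a holomorphic section of the associated $V$-bundle, normalized by
a moment map equation. The sections of a fixed bundle form a vector
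space. For circle actions they compute the resulting invariants by
applying the Riemann--Roch theorem to this space and integrating over
all bundles~\cite[Theorem~B]{CGMS}. We use the same idea with the ring
of integers of $F$ in place of the surface. A bundle is then an element
of $G(F)\backslash G(\A)$, its sections are the lattice points in a
box, and the space of bundles has a volume given by a Tamagawa number.

\medskip
\noindent{\bf Theorem~A.}
{\it Under $(H1)$ and $(H2)$ there is a thin set $Z_0\subset X(F)$ such
that~(\ref{eq:manin}) holds for every adelic metric on $-K_X$ and every
thin set $Z\supset Z_0$. The points counted in~(\ref{eq:manin}) become
equidistributed in $X(\A)^{\Br}$ with respect to $\tau$.}

\medskip
\noindent
For toric varieties formula~(\ref{eq:manin}) is due to
Batyrev--Tschinkel~\cite{BT}, with a torsor proof in the split case over
$\Q$ by Salberger~\cite{SAL}. For the flag varieties of $\GL_n$ it is
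due to Franke--Manin--Tschinkel~\cite{FMT} and Peyre~\cite{PE1}; see
also Thunder~\cite{TH}. Theorem~A applies as well to the moduli space of
stable representations of any acyclic quiver, provided that semistable
representations are stable~\cite{KING}. These spaces include the
Kronecker moduli spaces and many other Fano varieties~\cite{FRS}, often
with finite automorphism group. To our knowledge the conjecture was
open for this class. We obtain no error term.

Theorem~A follows from a count in which all heights are prescribed at
once, as proposed by Peyre~\cite{PE3}. The logarithmic heights form a
map $h:X(F)\to N:=\Hom(\Pic X,\R)$. Let $\kappa:N\to\R$ be evaluation on
$-K_X$ and let $\Lambda\subset N$ be the dual of the effective cone. For
$\psi\in C(X(\A))$, $\phi\in C_c(N)$, and $\beta\in N$ put
$$
   S(\beta) := \sum_{x\in X(F)\setminus Z}\psi(x)\,\phi(h(x)-\beta).
$$

\medskip
\noindent{\bf Theorem~B.}
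{\it Let $Z\supset Z_0$ be thin. Then $S(\beta)=O(e^{\kappa(\beta)})$
uniformly on $N$, and $S$ is supported within bounded distance of
$\Lambda$. There are finitely many open polyhedral cones
$\fc\subset\Lambda$, whose closures cover $\Lambda$, such that
$$
   e^{-\kappa(\beta)}S(\beta)\longrightarrow
   b(X)\int_{X(\A)^{\Br}}\psi\,d\tau\int_N\phi\,e^{\kappa}
$$
when $\beta\in\fc$ and the distance from $\beta$ to $\partial\fc$ tends
to infinity.}

\medskip
\noindent
The set $Z_0$ can be determined from the representation. As an example,
let $K$ be an \'etale $F$-algebra of odd degree $n\ge5$ and let $X_K$ be
the corresponding twist of $(\PP^1)^n/\!/\PGL_2$. Its {\bf boundary} is
the divisor where two of the $n$ points coincide.

\medskip
\noindent{\bf Theorem~C.}
{\it Formula~(\ref{eq:manin}) holds for $X_K$ with $Z$ the set of
rational points of the boundary. In particular, it holds for every
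smooth del Pezzo surface of degree five over a number field, with $Z$
the set of rational points on the union of the ten lines.}

\medskip
\noindent
The split quintic surface was treated by de la Bret\`eche~\cite{DLB}
over $\Q$ and by Bernert--Derenthal~\cite{BED} over number fields.
De la Bret\`eche--Fouvry~\cite{BF} and Heath-Brown--Loughran~\cite{HBL}
treated nonsplit surfaces with a conic bundle. We know of no earlier
proof for a quintic surface of Picard rank one, which is the generic
case, or for $n\ge7$.

The main difficulty is that the space of bundles is not compact. Bundles
far out in its cusps have more sections than the Riemann--Roch theorem
predicts. This problem is familiar from Bhargava's method of counting
integral orbits~\cite{BH,BY}, where the cusps are estimated for one
representation, or one family, at a time. We give an estimate that is
valid for all $(G,V)$. Outside a thin set, it shows that the bundles of
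degree $\beta$ concentrate near a single point $\eta(\beta)$ of the Weyl
chamber. This point may lie deep in a cusp, and then that cusp produces
the whole main term.

Several other ideas are borrowed. The dimension count behind the
estimate is modelled on the Grauert--M\"ulich argument, which
Lehmann--Riedl--Tanimoto~\cite{LRT} use to find exceptional sets over
function fields. The construction of $\eta(\beta)$ adapts the
instability theory of Kempf~\cite{KE}, Kirwan~\cite{KIR}, and
Ramanan--Ramanathan~\cite{RR}. We lift measures to torsors as
Salberger does~\cite{SAL}, and we sum over twists as Borovoi--Rudnick
do~\cite{BR}.

Section~\ref{sec:vortices} introduces arithmetic vortices and proves
the basic inequality. Section~\ref{sec:regular} constructs $\eta(\beta)$
and an associated presentation of a large open subset of $X$ as a
quotient of an affine space. The concentration theorem is proved in
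Section~\ref{sec:compact}. Section~\ref{sec:constant} computes the main
term and finishes the proofs of Theorems~A and~B, and
Section~\ref{sec:line} deduces Theorem~C. Appendix~\ref{app:sieve}
records the form of the geometric sieve that we need.


\section{The geometry of arithmetic vortices}\label{sec:vortices}

\subsection{Heights and measures}\label{sec:heights}

From now on $(H1)$ and $(H2)$ are in force. A bar denotes base change to
$\bar F\subset\C$. The variety $X$ is smooth and unirational and has
rational points. Hence $\bar X$ is simply connected~\cite{SE1},
$\Pic\bar X$ is a lattice, and $\Pic X$ is its Galois invariant part. We
regard the elements of $N$ as Galois invariant linear forms on
$\Pic\bar X$. The cone $\Lambda$ has interior points, and these are
strictly positive on every nonzero effective divisor of $\bar X$. Give
$N$ the Lebesgue measure for which $\Hom(\Pic X,\Z)$ has covolume one.
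Then
$$
   \alpha(X) := \frac1{(\rho-1)!}\int_\Lambda e^{-\kappa}.
$$
The metric defines measures $\tau_v:=\|\omega^{-1}\|_v|\omega|_v$ on
$X(F_v)$, where $\omega$ is any local volume form. Let $\lambda_v$ be the
local factor at $s=1$ of the Artin $L$-function of $\Pic\bar X$, with
$\lambda_v:=1$ at infinite places. Let $L^*$ be the leading coefficient
of this $L$-function at $s=1$ and let $\Delta$ be the discriminant of
$F$. The {\bf Tamagawa measure} is
$$
   \tau := L^*|\Delta|^{-\dim X/2}\prod_v\lambda_v^{-1}\tau_v.
$$
To define $h$, complete $-K_X$ to a basis of $\Pic X\otimes\Q$ and choose
adelic metrics on the other members. Thus $\log\Ht=\kappa\circ h$.

Heights lift to torsors. Let $X'\subset X$ be open with complement of
codimension at least two, and let $\pi:Y\to X'$ be a torsor under a
connected linear group $H$. A character $\chi\in X^*(H)$ defines a line
bundle $L_\chi$, whose local sections are the functions $f$ on $Y$ with
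$f(gy)=\chi(g)f(y)$. Suppose that these bundles span $\Pic X\otimes\Q$,
so that $N\subset\Hom(X^*(H),\R)$. Our choices put metrics on them, and
we define $h_v:Y(F_v)\to\Hom(X^*(H),\R)$ by
$$
   \|f\|_v(\pi(y)) = |f(y)|_v\,e^{-\langle\chi,h_v(y)\rangle}.
$$
The sum $h:=\sum_vh_v$ is continuous on $Y(\A)$. On $Y(F)$ it equals
$h\circ\pi$, by the product formula. Moreover,
\begin{equation}\label{eq:deg}
   h(gy)=\deg g+h(y),\qquad
   \langle\chi,\deg g\rangle:=\log|\chi(g)|_\A,
\end{equation}
for $g\in H(\A)$. This applies to $V^\circ\to X$, because
$\Pic\bar V^\circ=0$ and so $X^*(\bar G)\to\Pic\bar X$ is onto. The
character $\det V$ represents $-K_X$, and we use it to extend $\kappa$
to $\Hom(X^*(G),\R)$.

\subsection{Vortices over a number field}

By a {\bf cocharacter} we mean an element $\eta\in X_*(T)\otimes\R$ for
some torus $T\subset\bar G$. Its {\bf degree} is the linear form
$\deg\eta:\chi\mapsto\chi(\eta)$ on $X^*(\bar G)$. A cocharacter grades
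every representation $E$, and $E_{\ge t}$ denotes the sum of the weight
spaces of weight at least $t$. Let $P_\eta$ be the parabolic subgroup
with Lie algebra $\g_{\ge0}$ and let $U_\eta$ be its unipotent radical.
Put
$$
   W_\eta:=V_{\ge0},\qquad
   \nu(\eta):=\int_0^\infty\dim V_{\ge t}\,dt,\qquad
   r(\eta):=\int_0^\infty\dim\g_{\ge t}\,dt.
$$
So $\nu$ and $r$ are the sums of the positive weights on $V$ and on $\g$.

Fix a maximal $F$-split torus $T_0\subset G$ and a minimal parabolic
$F$-subgroup containing it. Let $\fa^+\subset\fa:=X_*(T_0)\otimes\R$ be
the closed positive Weyl chamber. For $\eta\in\fa$ define
$a_\eta\in T_0(\A)$ as follows. For every character $\chi$ of $T_0$, the
id\`ele $\chi(a_\eta)$ equals $e^{\chi(\eta)/[F:\Q]}$ at the infinite
places and $1$ at the finite places. Then $\deg a_\eta=\deg\eta$.

\begin{definition}\label{def:vortex}
Let $\Om\subset V^\circ(\A)$ be compact. A {\bf vortex over} $x\in X(F)$
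is a pair $(\eta,u)\in\fa^+\times V^\circ(F)$ such that
$$
   \pi(u)=x,\qquad u\in W_\eta,\qquad a_\eta^{-1}u\in\Om.
$$
\end{definition}

\begin{remark}\rm
The element $a_\eta$ is a metrized $G$-bundle of Harder--Narasimhan type
$\eta$. At almost all places the condition $a_\eta^{-1}u\in\Om$ makes $u$
integral, which corresponds to the equation $\bar\partial_Au=0$
of~\cite{CGMS}. If $X$ is a symplectic quotient, then at a complex place
every orbit meets a compact level set of the moment map, and $\Om$
stands in for this level set. As in~\cite{CGMS}, we shall count sections
without asking them to avoid $V\setminus V^\circ$. Those that meet it
are sieved out afterwards.
\end{remark}

We often use Hoffman's lemma~\cite{HO}. It says that the distance from a
point to a polyhedral cone is at most a constant times the largest
violation of the defining inequalities.

\begin{lemma}\label{le:exist}
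There is a compact set $\Om$ for which every $x\in\pi(V^\circ(F))$ has a
vortex $(\eta,u)$ over it. The difference $h(x)-\deg\eta$ is bounded.
\end{lemma}

\begin{proof}
For each place $v$ the map $V^\circ(F_v)\to X(F_v)$ is a principal
$G(F_v)$-bundle over an open and closed subset of a compact space. For
almost all $v$ the map $V^\circ(\Oo_v)\to X(\Oo_v)=X(F_v)$ is onto, by
the theorems of Lang and Hensel. So $V^\circ(\A)=G(\A)\Om_0$ with
$\Om_0$ compact. Reduction theory~\cite{GO} provides a compact set
$\Om_1\subset G(\A)$ with
$$
   G(\A)=G(F)\,\{a_\eta\,|\,\eta\in\fa^+\}\,\Om_1.
$$
Hence $x$ has a lift $u\in V^\circ(F)\cap a_\eta\Om_1\Om_0$ with
$\eta\in\fa^+$. If the component of $u$ of $T_0$-weight $\chi$ is
nonzero, the product formula gives $\chi(\eta)\ge-C$, with $C$
independent of $x$. By Hoffman's lemma we can move $\eta$ a bounded
distance within $\fa^+$ so that $\chi(\eta)\ge0$ for all these $\chi$.
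This only enlarges the compact set. The last assertion follows
from~(\ref{eq:deg}).
\end{proof}

The next lemma takes the place of the Riemann--Roch theorem. It bounds
the number of sections of $a_\eta$ from above and the number of its
automorphisms from below.

\begin{lemma}\label{le:RR}
For every compact $\Om\subset V(\A)$ there are a compact
$\Om^+\subset V(\A)$ and a constant $C$ with the following properties
for all $\eta\in\fa^+$.

\smallskip
\noindent{\bf (i)}
If $u\in V^\circ(F)\cap a_\eta\Om$, then the orbit $U_\eta(F)u$ has at
least $e^{r(\eta)}$ points in $a_\eta\Om^+$.

\smallskip
\noindent{\bf (ii)}
The set $\pi(V^\circ(F)\cap a_\eta\Om)$ has at most
$Ce^{\nu(\eta)-r(\eta)}$ elements.
\end{lemma}

\begin{proof}
Write $a:=a_\eta$ and $U:=U_\eta$. Only finitely many groups $U$ occur.
Choose a compact set $D$ with $U(F)D=U(\A)$. The volume of $aDa^{-1}$ is
$e^{r(\eta)}$ times that of $D$. Hence at least $e^{r(\eta)}$ translates
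$nD$ with $n\in U(F)$ meet $aDa^{-1}$. For these $n$ we have
$a^{-1}na\in D\cdot a^{-1}D^{-1}a$. This set lies in a fixed compact
set, because conjugation by $a^{-1}$ contracts $U$. The points $nu$ are
distinct since the action is free, and~(i) follows.

The set $V(F)\cap a\Om^+$ consists of points of a fixed lattice in a
box. Counting in each weight space separately bounds its size by
$Ce^{\nu(\eta)}$. Together with~(i) this gives~(ii).
\end{proof}

\subsection{The defect}

The {\bf defect} of a cocharacter is
$$
   \delta(\eta):=\int_0^\infty
   \bigl(\dim\g_{\le-t}-\dim V_{\le-t}\bigr)\,dt.
$$
Write $\kappa(\eta):=\tr(\eta|V)$, so that
$\kappa(\eta)=\kappa(\deg\eta)$ on $\fa$. The weights on $\g$ are
symmetric about zero, and therefore
\begin{equation}\label{eq:identity}
   \nu(\eta)-r(\eta)=\kappa(\eta)-\delta(\eta).
\end{equation}
The sign of the defect is governed by the proper map
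$$
   p_\eta:G\times_{P_\eta}W_\eta\to V,\qquad [g,u]\mapsto gu.
$$

\begin{definition}
A cocharacter $\eta$ is {\bf admissible} if $p_\eta$ is surjective. It
is {\bf exceptional} if it is not admissible, or if $p_\eta$ is
generically finite of degree at least two. It is {\bf regular} if
$p_\eta$ is birational and $\delta(\eta)=0$.
\end{definition}

\begin{lemma}\label{le:defect}
Let $\eta$ be admissible. Then $\delta(\eta)\ge0$, and in the case of
equality $\eta$ is exceptional or regular. If $\eta\ne0$, then
$\kappa(\eta)>0$.
\end{lemma}

\begin{proof}
By generic smoothness there is a point $u\in W_\eta\cap V^\circ$ with
$\g u+W_\eta=V$. For $t>0$ both $\g_{>-t}u$ and $W_\eta$ lie in
$V_{>-t}$. Hence $\xi\mapsto\xi u$ induces a surjection
$$
   \g/\g_{>-t}\longrightarrow V/V_{>-t}.
$$
So the integrand in the definition of $\delta$ is nonnegative. If
$\delta(\eta)=0$, it vanishes for small $t$. Then $\dim G/P_\eta$ equals
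the codimension of $W_\eta$, and $p_\eta$ is generically finite.

The map $\xi\mapsto\xi u$ is injective on $\g\otimes\C$ and sends
$\g_{\ge t}$ into $V_{\ge t}$. For small $t>0$ it also sends $\eta$ into
$V_{\ge t}$. Thus $\nu(\eta)>r(\eta)$ when $\eta\ne0$,
and~(\ref{eq:identity}) gives $\kappa(\eta)>0$.
\end{proof}

Suppose that $p_\eta$ is birational. Its {\bf Jacobian} is the polynomial
$$
   J(u):=\det\bigl(\g/\g_{\ge0}\to V/W_\eta,\ \xi\mapsto\xi u\bigr),
   \qquad u\in W_\eta.
$$
It is a semi-invariant of $P_\eta$, and its weight under $\eta$ is
$\delta(\eta)$. Let $u_0$ denote the component of $u$ of weight zero.
Then $\eta$ is regular if and only if $J(u)$ depends only on $u_0$. By
Zariski's main theorem the following are equivalent: $J(u)\ne0$; the
fibre $p_\eta^{-1}(u)$ is one point; $p_\eta$ is an isomorphism over a
neighbourhood of $u$. The locus in $V$ over which $p_\eta$ is not an
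isomorphism has codimension at least two.


\section{Regular cocharacters}\label{sec:regular}

\subsection{Existence and uniqueness}

The kernels of the weights of $T_0$ on $V\oplus\g$ cut $\fa^+$ into
finitely many relatively open rational polyhedral cones, the
{\bf cells}. On a cell $P_\eta$ and $W_\eta$ are constant, and $\delta$
is linear on its closure. If $\eta'$ lies in the closure of the cell of
$\eta$, then
\begin{equation}\label{eq:closure}
   W_\eta\subset W_{\eta'}.
\end{equation}
Hence the admissible elements of $\fa^+$ form a union of closed cells.
By Lemma~\ref{le:defect}, the set $\Gamma\subset\fa^+$ of regular
elements is a union of cells.

\begin{proposition}\label{prop:regular}
{\bf (i)}
The degree is injective on $\Gamma$.

\smallskip
\noindent{\bf (ii)}
An element of $N$ lies in $\Lambda$ if and only if it is the degree of
an admissible element of $\fa^+$. Every rational point of $\Lambda$ is
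the degree of an element of $\Gamma$.

\smallskip
\noindent{\bf (iii)}
The form $\kappa$ is positive on $\Lambda\setminus\{0\}$. Thus $-K_X$
is big.
\end{proposition}

\begin{proof}
In the first four steps all cocharacters are rational and we work over
$\bar F$. Since $V$ is faithful,
$\langle\eta,\eta'\rangle:=\tr(\eta\eta'|V)$ is an inner product on the
cocharacters of any torus. It is invariant under conjugation and under
the Galois group. Call two cocharacters equivalent if they are conjugate
under the parabolic subgroup of one of them. Equivalent cocharacters
have the same length and degree and define the same filtrations. Any two
parabolic subgroups share a maximal torus, so any two classes have
representatives in a common torus.

Fix a rational linear form $\beta$ on $X^*(\bar G)$. For $u\in V$ let
$C(u)$ be the set of classes $\eta$ of degree $\beta$ with
$u\in W_\eta$. Call $u$ general if it avoids the finitely many proper
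closed sets $GW_\eta$ with $\eta$ not admissible. For general $u$ every
member of $C(u)$ is admissible. Conversely, every admissible $\eta$ of
degree $\beta$ has a conjugate in $C(u)$.

\medskip
\noindent{\bf Step~1.}
{\it If $C(u)$ is not empty, it has a unique shortest element.}

\medskip
\noindent
Fix a maximal torus $T$. The cocharacters of $T$ that have a conjugate
in $C(u)$ form a finite union of rational polyhedra, one for each set of
weights that is the support of some $gu$. So the minimum is attained.
If two different classes attained it, their midpoint in a common torus
would be a shorter element of $C(u)$.

\medskip
\noindent{\bf Step~2.}
{\it If $u$ is general, the shortest element $\eta$ of $C(u)$ is
regular.}

\medskip
\noindent
The minimal length is the same for all general points $u'$. Each point
of $p_\eta^{-1}(u')$ gives a different conjugate of $\eta$ in $C(u')$.
By Step~1 this fibre is one point, so $p_\eta$ is birational.

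We claim that $\eta$ is also shortest in $C(u_0)$. Suppose that
$\eta'\in C(u_0)$ is shorter. Choose its representative and an element
$n\in U_\eta$ so that $\eta'$ and $\eta_1:=n\eta n^{-1}$ lie in one
torus. The component of $u_0$ of $\eta_1$-weight zero is $nu_0$, and so
$nu_0\in W_{\eta'}$. The vector $nu-nu_0$ has only positive
$\eta_1$-weights. Hence $nu\in W_{\eta''}$, where
$\eta'':=(1-s)\eta_1+s\eta'$ and $s>0$ is small and rational. Then
$n^{-1}\eta''n\in C(u)$ is shorter than $\eta$, a contradiction.

By the claim and Step~1, the fibre $p_\eta^{-1}(u_0)$ is one point. So
$J(u_0)\ne0$. Since $\eta$ fixes $u_0$, the weight $\delta(\eta)$ of $J$
is zero.

\medskip
\noindent{\bf Step~3.}
{\it A regular $\eta$ of degree $\beta$ is shortest in $C(u)$ for some
general $u$.}

\medskip
\noindent
For a suitable integer $m>0$ the form $m\langle\eta,\cdot\rangle$ is a
dominant character of $P_\eta$. Let $E$ be the irreducible
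representation with this highest weight and let $\ell\subset E$ be the
line fixed by $P_\eta$. The inverse of $p_\eta$ gives an equivariant
rational map $V\dashrightarrow G/P_\eta\to\PP(E)$. Lift it to a
polynomial map $c:V\to E$ with coprime coordinates. The lift is unique
up to a scalar. So it becomes equivariant once we twist $E$ by a
character $\chi$ of $\bar G$. It does not vanish where the rational map
is defined.

Choose a general $u\in W_\eta$ with $J(u)=J(u_0)\ne0$. Then each of
$c(u)$ and $c(u_0)$ spans $\ell$. As $\eta$ fixes $u_0$, the weight of
$\ell$ under $\eta$ is zero:
$$
   m\langle\eta,\eta\rangle+\langle\chi,\beta\rangle=0.
$$
Let $\eta'\in C(u)$, and represent $\eta$ and $\eta'$ in a common torus.
Since $u\in W_{\eta'}$, the weight of $c(u)$ under $\eta'$ is
nonnegative:
$$
   m\langle\eta,\eta'\rangle+\langle\chi,\beta\rangle\ge0.
$$
Thus $\langle\eta,\eta'\rangle\ge\langle\eta,\eta\rangle$, and $\eta'$ is
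at least as long as $\eta$.

\medskip
\noindent{\bf Step~4.}
{\it If $\beta\in\Lambda$, then $C(u)$ is not empty.}

\medskip
\noindent
The degrees of all $\eta$ with $u\in W_\eta$ form a finite union of
rational polyhedral cones. Passing to a common torus shows that this
union is convex. If it misses $\beta$, some character $\chi$ is
nonnegative on it and negative on $\beta$. The Hilbert--Mumford
criterion~\cite[Proposition~2.5]{KING} then gives a semi-invariant
polynomial that is nonzero at $u$ and whose character is a positive
multiple of $\chi$. So a positive power of $L_\chi$ is effective on
$\bar X$. This contradicts $\beta\in\Lambda$.

\medskip
\noindent{\bf Step~5.}
{\it Assertions~(i), (ii), and~(iii) hold.}

\medskip
\noindent
By Steps~1 and~3, two rational elements of $\Gamma$ of the same degree
are conjugate. Both are dominant, so they are equal. The pairs of equal
degree in a product of two cells form a relatively open rational cone,
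in which rational points are dense. This gives~(i).

Let $\beta\in\Lambda$ be rational and choose a general $u\in V(F)$. The
shortest class $\eta\in C(u)$ is regular and Galois invariant. So
$P_\eta$ is defined over $F$. The class has exactly one representative
in the centre of a given Levi $F$-subgroup of $P_\eta$, and this
representative is therefore defined over $F$. A $G(F)$-conjugate of it
lies in $\fa^+$. Thus $\beta\in\deg\Gamma$. Taking closures, we see that
every point of $\Lambda$ is the degree of an admissible element.

Conversely, let $\eta$ be admissible of degree $\beta\in N$. An effective
divisor on $X$ is cut out by a semi-invariant polynomial on $V$. This
polynomial is not identically zero on $W_\eta$, so its weight under
$\eta$ is nonnegative. Hence $\beta\in\Lambda$, which gives~(ii).
Assertion~(iii) follows from~(ii) and Lemma~\ref{le:defect}.
\end{proof}

\subsection{Chambers and charts}\label{sec:charts}

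A {\bf chamber} is a nonempty open subset of $N$ of the form
$\fc=N\cap\deg\gamma$, where $\gamma\subset\Gamma$ is a cell. By
Proposition~\ref{prop:regular} the chambers lie in $\Lambda$ and their
closures cover it. Fix a chamber $\fc$. Each $\beta\in\fc$ is the degree
of a unique $\eta(\beta)\in\Gamma$, which depends linearly on $\beta$. We
write $a_\beta:=a_{\eta(\beta)}$. The notation $\beta\to\infty$ means
that the distance from $\beta\in\fc$ to $\partial\fc$ tends to infinity.
In this limit every nonzero weight of $\eta(\beta)$ tends to $\pm\infty$.

The parabolic subgroup $P=MU$ of $\eta(\beta)$, with $M$ the centralizer
of $\eta(\beta)$, does not depend on $\beta\in\fc$. Neither does the
splitting $W=W_0\oplus W_+$ of $W_{\eta(\beta)}$ into zero and positive
weights. The group $P$ acts on $W/W_+=W_0$ through $M$.

\begin{proposition}\label{prop:chart}
{\bf (i)}
The group $M$ has an open orbit $O\subset W_0$. The set
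$X':=\pi(V^\circ\cap(O+W_+))$ is open, its complement in $X$ has
codimension at least two, and $W\cap\pi^{-1}(X')\subset O+W_+$.

\smallskip
\noindent{\bf (ii)}
Let $w\in O(F)$ have stabilizer $M_w$, and put
$$
   A:=w+W_+,\qquad A^\circ:=A\cap V^\circ,\qquad H:=M_wU.
$$
Then $A^\circ\to X'$ is an $H$-torsor, and $A\setminus A^\circ$ has
codimension at least two in $A$.

\smallskip
\noindent{\bf (iii)}
The group $H$ is connected, and $\chi\mapsto L_\chi$ is an isomorphism
from $X^*(\bar H)$ to $\Pic\bar X$.
\end{proposition}

\begin{proof}
Work over $\bar F$, fix $\beta\in\fc$, and write $\eta:=\eta(\beta)$.
The set $W':=\{u\in W\cap V^\circ\,|\,J(u)\ne0\}$ is a $P$-torsor over an
open subset of $X$ whose complement has codimension at least two.

We claim that no nonzero semi-invariant $f$ of $M$ on $W_0$, viewed as a
function on $W$, has a zero in $W'$. We may assume that $f$ is
irreducible and does not divide $J$. Then $p_\eta$ maps
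$G\times_P\{f=0\}$ onto an invariant divisor in $V$. Its equation
$\tilde f$ is a semi-invariant of $G$, and $\tilde f|_W$ is the product
of $f$ with factors of $J$. So $\tilde f|_W$ depends only on $u_0$ and
has weight zero under $\eta$. This says that $\beta$ vanishes on the
effective divisor that $\tilde f$ defines on $\bar X$. As $\beta$ is
interior to $\Lambda$, that divisor is zero. The claim follows.

A rational $M$-invariant function on $W_0$ is a quotient $f_1/f_2$ of
semi-invariants with the same character. Some combination $f_1-cf_2$
vanishes at a given point of $W'$, so the function is constant by the
claim. By Rosenlicht's theorem $M$ has an open orbit $O$. The
semi-invariant $J$ has no zero on $O$, so $p_\eta$ is an isomorphism over
$G(O+W_+)$. Every divisor in $W_0\setminus O$ is the zero set of a
semi-invariant. By the claim, $W'\setminus(O+W_+)$ has codimension at
least two. This gives~(i) and the first half of~(ii).

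A divisor in $(O+W_+)\setminus V^\circ$ would come from a divisor
$\{\tilde f=0\}$ in $V\setminus V^\circ$. The character of $\tilde f$
defines the trivial bundle on $\bar X$, so $\tilde f$ has weight zero
under $\eta$. Then $\tilde f|_W$ is a nonzero semi-invariant that depends
only on $u_0$, and it has no zero on $O+W_+$. Hence there is no such
divisor. Since $M$ permutes the fibres over $O$ transitively, the second
half of~(ii) follows.

By purity $\bar X'$ is simply connected. The quotient of $A^\circ$ by the
identity component of $H$ is a connected finite \'etale cover of it, so
$H$ is connected. By~(ii), $\bar A^\circ$ has trivial Picard group and
only constant units. This gives~(iii).
\end{proof}

Fix $w$. Since $U$ is unipotent, $H^1(F,H)=H^1(F,M_w)$. For every class
choose a cocycle with values in $M_w$ and twist $(A,A^\circ,H)$ by it.
We call the results the {\bf charts} of $\fc$ and denote them by the same
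letters. Assertions~(ii) and~(iii) hold for every chart. Each point of
$X'(F)$ lifts to a rational point of exactly one chart.

The cocharacters $\eta(\beta)$ belong to a split torus that is central
in $M$ and fixes $W_0$. This torus is unchanged by the twist. So, in
every chart, $a_\beta$ is a central element of $M_w(\A)$. Its degree is
$\beta$, as one checks on the characters of $G$. If $w$ is taken as the
origin, $a_\beta$ acts diagonally on $A$ with eigenvalues that tend to
infinity as $\beta\to\infty$. Its moduli on $A(\A)$ and on the adelic Lie
algebra of $H$ are $e^{\nu}$ and $e^{r}$, where
\begin{equation}\label{eq:index}
   \nu:=\nu(\eta(\beta)),\qquad r:=r(\eta(\beta)),\qquad
   \nu-r=\kappa(\beta).
\end{equation}


\section{Compactness}\label{sec:compact}

\subsection{The exceptional set}\label{sec:Z}

Twisting $(G,V,V^\circ)$ by a cocycle with values in $G$ gives another
triple that satisfies $(H1)$ for the same $X$. Since $X$ is proper,
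finitely many twists suffice to lift all points of
$X(F)$~\cite[Proposition~5.3.2]{SK}. Let $Z_0$ be the union of the
following sets.
\begin{description}
\item[(Z1)]
The sets $\pi(W_\eta(F)\cap V^\circ(F))$, where $(G,V)$ runs through
these twists and $\eta$ through the exceptional elements of $\fa^+$.
\item[(Z2)]
The sets $X(F)\setminus X'(F)$, one for each chamber.
\end{description}
The union in $(Z1)$ does not depend on the choice of $T_0$ and $\fa^+$,
because any two choices are conjugate under $G(F)$. There are finitely
many sets in all. A set of the first kind lies in the image of the
rational points of $(W_\eta\cap V^\circ)/P_\eta$. The map from this
variety to $X$ pulls back to $p_\eta$ over $V^\circ$. Hence $Z_0$ is thin.

\subsection{An a priori bound}

The next result applies to each of the twists. Vortices are taken with
respect to the set $\Om$ of Lemma~\ref{le:exist}.

\begin{proposition}\label{prop:apriori}
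For every $R>0$ there is a constant $C$ with the following properties.

\smallskip
\noindent{\bf (i)}
Let $(\eta,u)$ be a vortex over $x\notin Z_0$. Then $\delta(\eta)\ge0$ and
$h(x)$ lies within distance $C$ of $\Lambda$. Moreover, $\eta$ lies within
distance $C(1+\delta(\eta))$ of an element of $\Gamma$ whose degree is
in $N$.

\smallskip
\noindent{\bf (ii)}
Let $\beta\in N$ and $s\ge0$. At most $Ce^{\kappa(\beta)-s/2}$ points
$x\notin Z_0$ with $|h(x)-\beta|\le R$ lie under a vortex of defect at
least $s$.
\end{proposition}

\begin{proof}
Let $\bar\gamma$ be the closure of the cell of $\eta$.
By~(\ref{eq:closure}) and $(Z1)$, it contains no exceptional element.
Lemma~\ref{le:defect} shows that $\delta\ge0$ on $\bar\gamma$ and that the
face $\gamma_0:=\bar\gamma\cap\{\delta=0\}$ lies in $\Gamma$. The degree
of $\eta$ is within bounded distance of $h(x)\in N$. Apply Hoffman's lemma
to the cones $\bar\gamma\cap\deg^{-1}N$ and $\gamma_0\cap\deg^{-1}N$.
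Together with Proposition~\ref{prop:regular}~(ii) this gives~(i).

For~(ii) we may fix $\bar\gamma$. The degree is injective on the convex
cone $\gamma_0$, and hence on its span $\gamma_0-\gamma_0$. Consider the
vortices in question with $j\le\delta(\eta)<j+1$. Each such $\eta$ is
within $O(1+j)$ of $\gamma_0$ and has degree $\beta+O(1)$. So these $\eta$
form a set of diameter $O(1+j)$. Cover it by $O((1+j)^{\dim\fa})$ unit
balls with centres in the set. By Lemma~\ref{le:RR}
and~(\ref{eq:identity}), each ball accounts for $O(e^{\kappa(\beta)-j})$
points $x$. Now sum over the integers $j>s-1$.
\end{proof}

\subsection{Concentration}

\begin{theorem}\label{thm:compact}
Let $\fc$ be a chamber and let $R,\eps>0$. There are finitely many
distinct charts $A_i$ and compact sets $\Om_i\subset A_i^\circ(\A)$ such
that, for $\beta\in\fc$ far enough from $\partial\fc$, all but
$\eps e^{\kappa(\beta)}$ of the points $x\in X(F)\setminus Z_0$ with
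$|h(x)-\beta|\le R$ lie in
$$
   \bigcup_i\pi\bigl(A_i^\circ(F)\cap a_\beta\Om_i\bigr).
$$
\end{theorem}

\begin{proof}
We may treat the twists of Section~\ref{sec:Z} one at a time. Each of
them has a rational point over $X'$, so it is defined by a cocycle with
values in $M_w$. The cocharacters $\eta(\beta)$ are then defined over $F$
in the twisted group, and they remain regular. Choose $T_0$ and $\fa^+$
for the twisted group so that $\fa^+$ contains them.

\medskip
\noindent{\bf Step~1.}
{\it The assertion holds with compact sets $\Om_i\subset A_i(\A)$.}

\medskip
\noindent
By Proposition~\ref{prop:apriori}~(ii) we may discard the points under a
vortex of defect at least $s$, for a large constant $s$. Let $(\eta,u)$
be a vortex over one of the remaining points. By
Proposition~\ref{prop:apriori}~(i), $\eta$ is within bounded distance of a
regular element whose degree $\beta'\in N$ is within bounded distance of
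$\beta$. If $\beta$ is far from $\partial\fc$, then $\beta'\in\fc$, and
the regular element is $\eta(\beta')$ by
Proposition~\ref{prop:regular}~(i). Hence $\eta-\eta(\beta)$ is bounded,
and $a_\beta^{-1}u$ lies in a fixed compact subset of $V(\A)$.

The negative weights of $\eta(\beta)$ tend to $-\infty$. So the product
formula forces $u\in W$ when $\beta$ is far from $\partial\fc$. The
component $u_0$ is a rational point in a fixed compact subset of
$W_0(\A)$, and so it takes finitely many values. These lie in $O$, by
$(Z2)$ and Proposition~\ref{prop:chart}~(i). Over $\bar F$ an element of
$M$ carries $u_0+W_+$ to $w+W_+$. Thus $u_0+W_+$ is isomorphic to a chart,
compatibly with $\pi$ and with $a_\beta$.

\medskip
\noindent{\bf Step~2.}
{\it The sets $\Om_i$ can be replaced by compact subsets of
$A_i^\circ(\A)$.}

\medskip
\noindent
Fix $i$ and drop it from the notation. Let $\Om^+\subset A(\A)$ be given
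by Lemma~\ref{le:RR}~(i). For every $\eps'>0$, Lemma~\ref{le:sieve}~(i)
provides a compact $\Om'\subset A^\circ(\A)$ such that eventually at most
$\eps'e^\nu$ rational points lie in $a_\beta(\Om^+\setminus\Om')$. Suppose
that $x$ has a rational lift in $a_\beta\Om$ but none in $a_\beta\Om'$.
Then it has at least $e^r$ rational lifts in
$a_\beta(\Om^+\setminus\Om')$. By~(\ref{eq:index}) there are at most
$\eps'e^{\kappa(\beta)}$ such points $x$.
\end{proof}


\section{The leading constant}\label{sec:constant}

\subsection{Integration over the space of bundles}

Fix a chamber $\fc$ and a chart $(A,A^\circ,H)$. Let $du$ be the Haar
measure on $A(\A)$ for which $A(F)$ has covolume one. A left invariant
volume form $\omega_H$ over $F$ defines the Tamagawa measure
$$
   dg := (L^*)^{-1}|\Delta|^{-\dim H/2}\prod_v\lambda_v|\omega_H|_v
$$
on $H(\A)$. The factors $L^*$ and $\lambda_v$ are those of
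Section~\ref{sec:heights}, because $X^*(\bar H)=\Pic\bar X$. The measure
$d_rg:=|\det\Ad g|\,dg$ is right invariant and descends to
$H(F)\backslash H(\A)$. Its image under $\deg$ is $\Tam(H)$ times Lebesgue
measure on $N$, where $\Tam(H)$ is the {\bf Tamagawa number}.

The quotient of the volume forms on $A$ and $H$ identifies $-K_X$ with
the bundle of the character $\det_A/\det\Ad$. Here $\det_A$ is the
determinant of the linear part of the action. In particular,
\begin{equation}\label{eq:modulus}
   |{\det}_Ag|\,dg=e^{\kappa(\deg g)}\,d_rg.
\end{equation}
Let $\sigma$ be a local section of $\pi$ over $F_v$. In the coordinates
$u=g\sigma(x)$ we have $du_v=|\det_Ag|_v|\omega_H|_v|\omega|_v$, for a
local volume form $\omega$ on $X$ with
$\|\omega^{-1}\|_v=e^{-\kappa(h_v(\sigma(x)))}$. So the measure
$e^{-\kappa(h_v(u))}du_v$ is the product of $\tau_v$ with the right Haar
measure. Taking the product over all places gives
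\begin{equation}\label{eq:fubini}
   \int_{A^\circ(\A)}\Psi(u)\,e^{-\kappa(h(u))}\,du
   =\int_{\pi(A^\circ(\A))}
    \left(\int_{H(\A)}\Psi(g^{-1}u)\,dg\right)d\tau(\pi(u))
\end{equation}
for $\Psi\in C_c(A^\circ(\A))$.

\begin{proposition}\label{prop:count}
Let $Z\subset X(F)$ be thin and let $\psi\in C_c(X'(\A))$ and
$\phi\in C_c(N)$ be nonnegative. Let $S_A(\beta)$ be the sum of
$\psi(x)\phi(h(x)-\beta)$ over $x\in\pi(A^\circ(F))\setminus Z$. For a
compact $\Om\subset A^\circ(\A)$ let $S_\Om(\beta)$ be the part of this sum
with $x\in\pi(A^\circ(F)\cap a_\beta\Om)$. Then
$$
   \limsup_{\beta\to\infty}e^{-\kappa(\beta)}S_\Om(\beta)
   \le I\le
   \liminf_{\beta\to\infty}e^{-\kappa(\beta)}S_A(\beta),
$$
where
$$
   I:=\Tam(H)\int_{\pi(A^\circ(\A))}\psi\,d\tau\int_N\phi\,e^\kappa.
$$
\end{proposition}

\begin{proof}
Since $H$ is connected, $A^\circ(\A)$ is a principal $H(\A)$-bundle over an
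open and closed subset of $X'(\A)$. A partition of unity therefore gives
a nonnegative $\Psi\in C_c(A^\circ(\A))$ with
$\int\Psi(g^{-1}u)\,dg=\psi(\pi(u))$. For a compact set $D\subset M_w(\A)$
put $H_D:=H(F)U(\A)D$. The sets $H(F)\backslash H_D$ are compact and
exhaust $H(F)\backslash H(\A)$. For $u\in A^\circ(F)$ and $x=\pi(u)$ define
$$
   \psi_{D,\beta}(x):=\int_{H_Da_\beta}\Psi(g^{-1}u)\,dg\le\psi(x),\qquad
   S_D(\beta):=\sum_{x\in\pi(A^\circ(F))}\psi_{D,\beta}(x)\phi(h(x)-\beta).
$$

\medskip
\noindent{\bf Step~1.}
{\it As $\beta\to\infty$, the function $e^{-\kappa(\beta)}S_D(\beta)$ has a
limit $I_D$. These limits increase to $I$ as $D$ grows.}

\medskip
\noindent
The group $H(F)$ acts simply transitively on the rational lifts of $x$.
Hence
$$
   S_D(\beta)=\int_{H(F)\backslash H_Da_\beta}\;
   \sum_{u\in A^\circ(F)}\Psi(g^{-1}u)\,\phi(h(u)-\beta)\,dg.
$$
Each point of the domain has a representative $g=nma_\beta$ with $m\in D$
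and $n$ in a fixed compact subset of $U(\A)$. So $g=a_\beta k$, where
$k=(a_\beta^{-1}na_\beta)m$ stays in a fixed compact set. The inner sum is
$\sum_u\Psi_k(a_\beta^{-1}u)$ with $\Psi_k(u):=\Psi(k^{-1}u)\phi(h(u))$.
These functions have a common compact support and depend continuously on
$k$ in the supremum norm. By Lemma~\ref{le:sieve}~(ii) the inner sum equals
$$
   |{\det}_Ag|\int\Psi(u)\,\phi(\deg g+h(u)-\beta)\,du+o(e^\nu),
$$
uniformly in $g$. The domain has $dg$-measure $O(e^{-r})$, so the error
contributes $o(e^{\kappa(\beta)})$. In the main term
use~(\ref{eq:modulus}) and the right invariance of $d_rg$. The result is
$e^{\kappa(\beta)}I_D$ with
$$
   I_D=\int_{H(F)\backslash H_D}\int
   e^{\kappa(\deg g)}\,\Psi(u)\,\phi(\deg g+h(u))\,du\,d_rg.
$$
As $D$ grows this increases to
$\Tam(H)\int_N\phi\,e^\kappa\int\Psi\,e^{-\kappa\circ h}\,du$, which equals
$I$ by~(\ref{eq:fubini}).

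\medskip
\noindent{\bf Step~2.}
{\it The points of $Z$ contribute $o(e^{\kappa(\beta)})$ to $S_D(\beta)$.}

\medskip
\noindent
The closure of $Z$ in $X(\A)$ has $\tau$-measure zero. For a proper closed
subvariety this is clear. The image of a cover of degree at least two
misses a fixed positive proportion of the residue classes modulo $v$ for
infinitely many places $v$~\cite[Section~3.6]{SE2}, so its closure is null
as well. Choose $\psi_1\in C_c(X'(\A))$ with $0\le\psi_1\le1$ and small
integral, equal to one where the closure of $Z$ meets the support of
$\psi$. Then apply Step~1 to $\psi\psi_1$ and $\Psi\cdot(\psi_1\circ\pi)$.

\medskip
\noindent{\bf Step~3.}
{\it Both inequalities hold.}

\medskip
\noindent
The right one follows from Steps~1 and~2 and $\psi_{D,\beta}\le\psi$. For
the left one let $u\in a_\beta\Om$. The action of $H(\A)$ on $A^\circ(\A)$
is proper. So $\Psi(g^{-1}u)\ne0$ confines $a_\beta^{-1}g$ to a compact
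set, which lies in $U(\A)D$ for some $D$ independent of $\beta$. Since
$a_\beta U(\A)D=U(\A)Da_\beta$, we get $\psi_{D,\beta}(x)=\psi(x)$. Thus
$S_\Om\le S_D$, and Step~1 applies.
\end{proof}

\subsection{The sum over all charts}

We need three facts about a connected linear group $H$ over $F$. First,
$\Pic H$ is the group of central extensions of $H$ by $\Gm$. An $H$-torsor
$Y\to X'$ over a smooth variety therefore defines a map
$\Pic H\to\Br X'$, which commutes with base change, and the sequence
\begin{equation}\label{eq:sansuc}
   \Pic Y\to\Pic H\to\Br X'\to\Br Y
\end{equation}
is exact (\cite[Proposition~6.10]{SAN}, \cite[Theorem~2.8]{BOD}). Second,
the same construction over the local fields gives Kottwitz's exact
sequence of pointed sets~\cite[Theorem~3.1]{CTX}
\begin{equation}\label{eq:kottwitz}
   H^1(F,H)\to\bigoplus_vH^1(F_v,H)\to\Hom(\Pic H,\Q/\Z).
\end{equation}
Third, the kernel $\Sha(H)$ of the first map in~(\ref{eq:kottwitz}) is
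finite and
\begin{equation}\label{eq:tam}
   \Tam(H)=\#\Pic H\,/\,\#\Sha(H).
\end{equation}
This is Sansuc's formula~\cite[Th\'eor\`eme~10.1]{SAN}, combined with
Weil's conjecture~\cite{KO} and the Hasse principle~\cite[Chapter~6]{PR}
for simply connected groups.

\begin{lemma}\label{le:twists}
For $x\in X'(\A)$, the sum of $\Tam(H)$ over all charts with
$x\in\pi(A^\circ(\A))$ equals $b(X)$ if $x\in X(\A)^{\Br}$. Otherwise the
sum is empty.
\end{lemma}

\begin{proof}
For every chart we have $\Pic A^\circ=0$. By purity,
$\Br A^\circ=\Br A=\Br F$ and $\Br X'=\Br X$. So~(\ref{eq:sansuc}) gives
$\Br X=\Br F\oplus\Pic H$, and $\#\Pic H=b(X)$.

Now take the untwisted chart. Its fibres over $x$ define a family
$t\in\bigoplus_vH^1(F_v,H)$. The point $x$ lifts to the twist by
$z\in H^1(F,H)$ exactly when $z$ localizes to $t$. The image of $t$
in~(\ref{eq:kottwitz}) is the Brauer--Manin pairing of $x$ with $\Pic H$.
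Hence such a $z$ exists if and only if $x\in X(\A)^{\Br}$. In that case
let $m$ be the number of these classes. Twisting by any one of them
identifies the set of all of them with $\Sha$ of the twisted group.
By~(\ref{eq:tam}), each of the $m$ charts has Tamagawa number $b(X)/m$.
\end{proof}

\subsection{The asymptotic formulas}

\begin{proof}[Proof of Theorem~B]
The uniform bound and the statement about the support follow from
Lemma~\ref{le:exist} and Proposition~\ref{prop:apriori} with $s=0$,
applied to each twist.

For the limit we may assume that $\psi$ and $\phi$ are nonnegative. The
set $X'(\A)$ has full measure in $X(\A)$. Indeed, $X\setminus X'$ is null at
each place. It has codimension at least two, so
$X(\Oo_v)\setminus X'(\Oo_v)$ has relative measure $O(q_v^{-2})$, where
$q_v$ is the size of the residue field. These numbers are summable.

Let $\psi_0\in C_c(X'(\A))$ with $0\le\psi_0\le\psi$. Different charts cover
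disjoint sets of rational points. So $S(\beta)$ is at least the sum of the
$S_A(\beta)$, formed with $\psi_0$, over any finite set of charts. Apply
Proposition~\ref{prop:count}, and let $\psi_0$ and the set of charts
increase. By Lemma~\ref{le:twists}, the lower limit of
$e^{-\kappa(\beta)}S(\beta)$ is at least the asserted value.

For the upper limit take $A_i$ and $\Om_i$ from Theorem~\ref{thm:compact},
and choose $\psi_0$ equal to $\psi$ on the compact sets $\pi(\Om_i)$. Then
$$
   S(\beta)\le\sum_iS_{\Om_i}(\beta)
   +\eps\,\|\psi\|_\infty\|\phi\|_\infty\,e^{\kappa(\beta)}.
$$
Apply Proposition~\ref{prop:count} and Lemma~\ref{le:twists} once more, and
let $\eps$ tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Let $\psi\ge0$, and let $n(L)$ be the sum of $\psi(x)$ over
$x\in X(F)\setminus Z$ with $\log\Ht(x)\le L$. Choose $\phi\ge0$ with
integral one, supported where $|\kappa|\le\eps$. Then
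$$
   n(L-\eps)\le\int_{\kappa(\beta)\le L}S(\beta)\,d\beta\le n(L+\eps).
$$
By Proposition~\ref{prop:regular}~(iii), $\kappa$ is proper on $\Lambda$, and
$$
   \int_{\Lambda\cap\{\kappa\le L\}}e^\kappa
   =\alpha(X)\int_0^Le^tt^{\rho-1}\,dt\sim\alpha(X)e^LL^{\rho-1}.
$$
The boundaries of the chambers are cones of dimension $\rho-1$ in
$\Lambda$. By the uniform bound in Theorem~B, the points $\beta$ within any
fixed distance of them contribute $o(e^LL^{\rho-1})$ to the integral of
$S$. This includes the part of the support of $S$ outside $\Lambda$. On the
rest of $\Lambda$ the limit in Theorem~B applies. Since $\int\phi\,e^\kappa$
lies between $e^{-\eps}$ and $e^\eps$, letting $\eps\to0$ gives
$$
   \lim_{L\to\infty}\frac{n(L)}{e^LL^{\rho-1}}
   =\alpha(X)\,b(X)\int_{X(\A)^{\Br}}\psi\,d\tau.
$$
The set $X(\A)^{\Br}$ is open and not empty, so its measure is positive.
The case $\psi=1$ is~(\ref{eq:manin}), and the general case is
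equidistribution.
\end{proof}


\section{Points on the projective line}\label{sec:line}

Let $K$ be an \'etale $F$-algebra of odd degree $n\ge5$, and put
$$
   V:=F^2\otimes_FK,\qquad G:=(\GL_2\times R_{K/F}\Gm)/\Gm,
$$
where we divide by the subgroup that acts trivially. Over $\bar F$ a point
of $V$ is a tuple $(v_1,\dots,v_n)$ of vectors in the plane. Let $V^\circ$
consist of the tuples of nonzero vectors such that no line contains more
than $n/2$ of them. This is the stable locus for equal weights, and it is
also the semistable locus because $n$ is odd. Each such tuple spans at
least three different lines, so the action is free. Hence
$X_K:=V^\circ/G$ satisfies $(H1)$ and $(H2)$. Its boundary is the union of
the divisors $v_i\wedge v_j=0$. The complement of $V^\circ$ has codimension
at least two. So $\Pic\bar X_K=X^*(\bar G)$, and $\rho$ is the number of
field factors of $K$.

\begin{proof}[Proof of Theorem~C]
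By Theorem~A it suffices to show that $Z_0$ lies in the boundary. We check
this over $\bar F$, so the argument covers all twists. A cocharacter $\eta$
acts on the $i$th plane with weights $\beta_i\pm\xi$, where $\xi\ge0$. Thus
$W_\eta$ is a sum of subspaces $E_i$, each of which is zero, a line, or the
whole plane. All lines that occur are the same line.

If some $E_i$ is zero, or if two of them are lines, then
$\pi(W_\eta\cap V^\circ)$ lies in the boundary. If exactly one is a line and
the others are planes, then $p_\eta$ is birational. If all are planes, then
$p_\eta$ is the identity for $\xi=0$ and a $\PP^1$-bundle for $\xi>0$. In the
last two cases $\eta$ is not exceptional. So the sets $(Z1)$ lie in the
boundary.

Now let $\eta=\eta(\beta)$ with $\beta$ in a chamber. The semi-invariant
$v_i\wedge v_j$ has weight $\beta_i+\beta_j$, and this is positive because
$\beta$ is interior to $\Lambda$. If $\xi=0$, then $M=G$ and at most one
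$\beta_i$ vanishes. So $W_0$ is zero or a single plane. If $\xi>0$, then
exactly one $E_i$ is a line, and
$$
   0=\delta(\eta)=2\xi-(\xi-\beta_i)=\xi+\beta_i.
$$
For $j\ne i$ we get $\beta_j-\xi=\beta_j+\beta_i>0$, and so $W_0=E_i$. In
all cases either $W_0=O=\{0\}$, or $O=W_0\setminus\{0\}$ and the component
$u_0$ is one of the vectors $v_i$. These are nonzero on $V^\circ$. Hence
$X'=X$, and the sets $(Z2)$ are empty.

For $n=5$ the variety $\bar X_K$ is the del Pezzo surface of degree five,
and the boundary is the union of its ten lines. Its automorphism group is
the symmetric group permuting the five points. So its forms over $F$ are
exactly the surfaces $X_K$; see~\cite[Section~3.1]{SK}.
\end{proof}


\appendix

\section{The geometric sieve}\label{app:sieve}

We use Ekedahl's sieve~\cite{EK} for boxes with unequal sides, as proved
by Poonen~\cite[Lemma~5.1]{PO}. Let $f,f'\in\Z[x_1,\dots,x_m]$ be coprime
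over $\Q$. Consider the proportion of integer points in
$\prod_i[-B_i,B_i]$ at which $f$ and $f'$ have a common prime factor larger
than $p_0$. Its upper limit for $\min_iB_i\to\infty$ tends to zero as
$p_0\to\infty$.

Let $(A,A^\circ,H)$ be a chart, and define a measure on $A(\A)$ by
$$
   \mu_\beta(Y):=e^{-\nu}\,\#\bigl(A(F)\cap a_\beta Y\bigr).
$$

\begin{lemma}\label{le:sieve}
{\bf (i)}
For every compact $\Om\subset A(\A)$ and every $\eps>0$ there is a compact
$\Om'\subset A^\circ(\A)$ with
$\limsup_{\beta\to\infty}\mu_\beta(\Om\setminus\Om')<\eps$.

\smallskip
\noindent{\bf (ii)}
For every $\Psi\in C_c(A^\circ(\A))$ we have
$\int\Psi\,d\mu_\beta\to\int\Psi\,du$ as $\beta\to\infty$.
\end{lemma}

\begin{proof}
For functions in $C_c(A(\A))$ the limit in~(ii) is the convergence of
Riemann sums, because all eigenvalues of $a_\beta$ tend to infinity.

Fix a compact $\Om\subset A(\A)$. Choose coordinates on $A$ that
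diagonalize $a_\beta$ and make $\Om$ integral at all finite places. By
Proposition~\ref{prop:chart}~(ii) there are coprime polynomials $f,f'$ with
coefficients in $\Oo_F$ that vanish on $A\setminus A^\circ$. Expand the
coordinates in a $\Z$-basis of $\Oo_F$. The norms of $f$ and $f'$ become
polynomials over $\Z$. They are coprime, because over $\bar F$ the factors
for different embeddings of $F$ involve independent variables. For almost
all $v$, an integral point outside $A^\circ(\Oo_v)$ makes both norms
divisible by the prime below $v$. So the sieve gives
\begin{equation}\label{eq:tail}
   \lim_{\Sigma}\,\limsup_{\beta\to\infty}\,
   \mu_\beta\{u\in\Om\,|\,u_v\notin A^\circ(\Oo_v)
   \mbox{ for some }v\notin\Sigma\}=0,
\end{equation}
where $\Sigma$ runs through increasing finite sets of places.

For~(i) take
$\Om':=\prod_{v\in\Sigma}\Om_v\times\prod_{v\notin\Sigma}A^\circ(\Oo_v)$.
First choose $\Sigma$ by~(\ref{eq:tail}). Then choose compact sets
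$\Om_v\subset A^\circ(F_v)$ so large that the points of $\Om$ with
$u_v\notin\Om_v$ for some $v\in\Sigma$ lie in a compact set of small
measure. This is possible because $A\setminus A^\circ$ is null at each place.

For~(ii) we may assume, by uniform approximation, that $\Psi$ is the product
of a function of finitely many components with the indicator functions of
$A^\circ(\Oo_v)$ at all other places. Outside a large set $\Sigma$ replace
these by the indicator functions of $A(\Oo_v)$. The new function lies in
$C_c(A(\A))$. As $\Sigma$ grows, the change in $\int\Psi\,d\mu_\beta$ becomes
negligible by~(\ref{eq:tail}), and the change in $\int\Psi\,du$ tends to
zero by dominated convergence.
\end{proof}


\begin{thebibliography}{99}
\small

\bibitem{BT} V.~Batyrev, Y.~Tschinkel,
Manin's conjecture for toric varieties,
{\it J.~Algebraic Geom.} {\bf 7} (1998), 15--53.

\bibitem{BED} C.~Bernert, U.~Derenthal,
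Points of bounded height on quintic del Pezzo surfaces over number
fields, Preprint, 2024.

\bibitem{BH} M.~Bhargava,
The density of discriminants of quartic rings and fields,
{\it Ann.~of Math.} {\bf 162} (2005), 1031--1063.

\bibitem{BY} M.~Bhargava, A.~Yang,
On the number of integral binary $n$-ic forms having bounded Julia
invariant, {\it Bull.~London Math.~Soc.} {\bf 54} (2022), 1232--1248.

\bibitem{BOD} M.~Borovoi, C.~Demarche,
Manin obstruction to strong approximation for homogeneous spaces,
{\it Comment.~Math.~Helv.} {\bf 88} (2013), 1--54.

\bibitem{BR} M.~Borovoi, Z.~Rudnick,
Hardy--Littlewood varieties and semisimple groups,
{\it Invent.~Math.} {\bf 119} (1995), 37--66.

\bibitem{DLB} R.~de la Bret\`eche,
Nombre de points de hauteur born\'ee sur les surfaces de del Pezzo de
degr\'e~5, {\it Duke Math.~J.} {\bf 113} (2002), 421--464.

\bibitem{BF} R.~de la Bret\`eche, \'E.~Fouvry,
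L'\'eclat\'e du plan projectif en quatre points dont deux conjugu\'es,
{\it J.~Reine Angew.~Math.} {\bf 576} (2004), 63--122.

\bibitem{CGMS} K.~Cieliebak, A.R.~Gaio, I.~Mundet i Riera, D.A.~Salamon,
The symplectic vortex equations and invariants of Hamiltonian group
actions, {\it J.~Symplectic Geom.} {\bf 1} (2002), 543--645.

\bibitem{CTX} J.-L.~Colliot-Th\'el\`ene, F.~Xu,
Brauer--Manin obstruction for integral points of homogeneous spaces and
representation by integral quadratic forms,
{\it Compositio Math.} {\bf 145} (2009), 309--363.

\bibitem{DLTT} R.~Das, B.~Lehmann, S.~Tanimoto, P.~Tosteson,
Homological stability and Manin's conjecture for rational curves on
quartic del Pezzo surfaces, Preprint {\it arXiv:2506.17071}.

\bibitem{EK} T.~Ekedahl,
An infinite version of the Chinese remainder theorem,
{\it Comment.~Math.~Univ.~St.~Paul.} {\bf 40} (1991), 53--59.

\bibitem{FMT} J.~Franke, Yu.I.~Manin, Y.~Tschinkel,
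Rational points of bounded height on Fano varieties,
{\it Invent.~Math.} {\bf 95} (1989), 421--435.

\bibitem{FRS} H.~Franzen, M.~Reineke, S.~Sabatini,
Fano quiver moduli,
{\it Canad.~Math.~Bull.} {\bf 64} (2021), 984--1000.

\bibitem{GO} R.~Godement,
Domaines fondamentaux des groupes arithm\'etiques,
{\it S\'eminaire Bourbaki} 1962/63, Expos\'e 257.

\bibitem{HBL} D.R.~Heath-Brown, D.~Loughran,
Manin's conjecture for quintic del Pezzo surfaces with a conic bundle
structure, Preprint, 2025.

\bibitem{HO} A.J.~Hoffman,
On approximate solutions of systems of linear inequalities,
{\it J.~Research Nat.~Bur.~Standards} {\bf 49} (1952), 263--265.

\bibitem{KE} G.~Kempf,
Instability in invariant theory,
{\it Ann.~of Math.} {\bf 108} (1978), 299--316.

\bibitem{KING} A.D.~King,
Moduli of representations of finite dimensional algebras,
{\it Quart.~J.~Math.} {\bf 45} (1994), 515--530.

\bibitem{KIR} F.~Kirwan,
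{\it Cohomology of Quotients in Symplectic and Algebraic Geometry},
Mathematical Notes {\bf 31}, Princeton, 1984.

\bibitem{KO} R.~Kottwitz,
Tamagawa numbers, {\it Ann.~of Math.} {\bf 127} (1988), 629--646.

\bibitem{LRT} B.~Lehmann, E.~Riedl, S.~Tanimoto,
Non-free sections of Fano fibrations, Preprint {\it arXiv:2301.01695}.

\bibitem{LST} B.~Lehmann, A.K.~Sengupta, S.~Tanimoto,
Geometric consistency of Manin's conjecture,
{\it Compositio Math.} {\bf 158} (2022), 1375--1427.

\bibitem{PE1} E.~Peyre,
Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano,
{\it Duke Math.~J.} {\bf 79} (1995), 101--218.

\bibitem{PE2} E.~Peyre,
Points de hauteur born\'ee, topologie ad\'elique et mesures de Tamagawa,
{\it J.~Th\'eor.~Nombres Bordeaux} {\bf 15} (2003), 319--349.

\bibitem{PE3} E.~Peyre,
Beyond heights: slopes and distribution of rational points, in:
{\it Arakelov Geometry and Diophantine Applications},
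Lecture Notes in Math.~{\bf 2276}, Springer, 2021.

\bibitem{PR} V.~Platonov, A.~Rapinchuk,
{\it Algebraic Groups and Number Theory}, Academic Press, 1994.

\bibitem{PO} B.~Poonen,
Squarefree values of multivariable polynomials,
{\it Duke Math.~J.} {\bf 118} (2003), 353--373.

\bibitem{RR} S.~Ramanan, A.~Ramanathan,
Some remarks on the instability flag,
{\it T\^ohoku Math.~J.} {\bf 36} (1984), 269--291.

\bibitem{SAL} P.~Salberger,
Tamagawa measures on universal torsors and points of bounded height on
Fano varieties, {\it Ast\'erisque} {\bf 251} (1998), 91--258.

\bibitem{SAN} J.-J.~Sansuc,
Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires
sur un corps de nombres,
{\it J.~Reine Angew.~Math.} {\bf 327} (1981), 12--80.

\bibitem{SE1} J.-P.~Serre,
On the fundamental group of a unirational variety,
{\it J.~London Math.~Soc.} {\bf 34} (1959), 481--484.

\bibitem{SE2} J.-P.~Serre,
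{\it Topics in Galois Theory}, Jones and Bartlett, 1992.

\bibitem{SK} A.~Skorobogatov,
{\it Torsors and Rational Points}, Cambridge University Press, 2001.

\bibitem{TH} J.L.~Thunder,
Asymptotic estimates for rational points of bounded height on flag
varieties, {\it Compositio Math.} {\bf 88} (1993), 155--186.

\end{thebibliography}
\end{document}
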